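\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\QM}{QM}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
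\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Homotopy Type of the Space of Special Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,D)$ be a klt Fano pair of any dimension with a $\QQ$-complement $\Delta$. We prove that the space of special valuations in the dual complex of $(X,D+\Delta)$ is homotopy equivalent to the open subset where the log discrepancy is smaller than the pseudo-effective threshold. Degree arguments then give numerical criteria for finite generation, for local finiteness of the induced degenerations, and for the existence of toric degenerations. With no complement fixed, we show that the special valuations destabilizing a K-unstable Fano pair form a weakly contractible space. The same holds for the Koll\'ar valuations of a klt singularity with normalized volume below a given bound. The main tool is a continuous selection theorem for special valuations.
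\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,D)$ be a projective klt pair of dimension $n$ with $L=-(K_X+D)$ ample. A quasi-monomial valuation $v$ is \emph{special} if the associated graded ring of the section ring of $L$ is finitely generated and the resulting degeneration of $(X,D)$ is klt. Divisorial special valuations encode the special test configurations of Li and Xu \cite{LX14}. Those of higher rank arise as minimizers in K-stability \cite{LXZ22}, and their local counterparts, the Koll\'ar valuations, govern stable degenerations of singularities \cite{XZ25}.

A \emph{$\QQ$-complement} is an effective divisor $\Delta\sim_\QQ L$ with $(X,D+\Delta)$ log canonical. We view its dual complex $\cD=\cD(X,D+\Delta)$ as the space of lc places up to scaling, and write $\cD^{KV}\subseteq\cD$ for the subspace of special valuations.

\begin{question}[{\cite[Question 1.1]{Pen25}, cf. \cite[Question 1.5]{LX24}, \cite[Problem 41]{XZ26}}]\label{q:main}
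Which points of $\cD$ are special, and what is the topology of $\cD^{KV}$?
\end{question}

For klt singularities, Liu and Xu \cite{LX24} proved that the analogous space is path connected. Peng \cite{Pen25} answered Question~\ref{q:main} for smooth del Pezzo surfaces with a nodal anticanonical curve. There $\cD^{KV}$ is empty, an open interval with a locally finite chamber decomposition, or a circle with finitely many chambers. Peng conjectured that local finiteness holds in the interior of $\cD^{KV}$ in general \cite[Conjecture 1.2]{Pen25}. Higher dimensions are more complicated: Liu \cite{Liu26} found a complement on $\PP^3$ for which $\cD^{KV}$ is neither connected nor locally closed.

We determine the homotopy type of $\cD^{KV}$ for every klt Fano pair and every complement. Let $A=A_{X,D}$ be the log discrepancy, and put
\[
T(v)=\sup\{v(G): 0\leq G\sim_\QQ L\},\qquad \cD^+=\{v\in\cD: A(v)<T(v)\}.
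\]
The set $\cD^+$ is open in $\cD$, and its definition does not involve finite generation.

\begin{theorem}\label{thm:homotopy}
The space $\cD^{KV}$ is an absolute neighborhood retract. It is contained in $\cD^+$, and the inclusion $\cD^{KV}\hookrightarrow\cD^+$ is a homotopy equivalence.

Moreover, if $H_k(\cD^+;\ZZ/2)\neq0$, then $(X,D)$ has a special degeneration with a faithful action of a torus of rank $k+1$.
\end{theorem}

The same method gives information on the set $\cD^{KV}$ itself. Call $v\in\cD^+$ \emph{exposed} if for each $w\in\cD\setminus\{v\}$ there is an effective $G\sim_\QQ L$ with
\[
v(G)>A(v)\quad\text{and}\quad w(G)\leq A(w).
\]
Call $\cD$ a \emph{cycle} if it is nonempty of pure dimension $d$ and each $(d-1)$-cell lies in an even number of $d$-cells. This holds, for instance, if $K_X+D+\Delta\sim0$ and $d=n-1$ (Remark~\ref{rem:cycle}).

\begin{theorem}\label{thm:exposed}
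\leavevmode
\begin{itemize}
\item[(a)] Every point of $\cD^{KV}$ is exposed, and every exposed point is a limit of points of $\cD^{KV}$.
\item[(b)] Suppose $\cD$ is a cycle, and let $O\subseteq\cD$ be an open set of exposed points. Then $O\subseteq\cD^{KV}$. Moreover, $O$ is the union of a locally finite family of closed rational simplices, stable under taking faces, such that the induced degeneration is constant on the relative interior of each simplex.
\end{itemize}
\end{theorem}

Taking $O$ to be the interior of $\cD^{KV}$ gives the local finiteness predicted by Peng whenever $\cD$ is a cycle. For the whole dual complex a much weaker hypothesis is enough.

\begin{theorem}\label{thm:finite}
If $\cD$ is a cycle, the following are equivalent.
\begin{itemize}
\item[(a)] $A(v)<T(v)$ for all $v\in\cD$.
\item[(b)] Every $v\in\cD$ is special.
\item[(c)] Every $v\in\cD$ is special, and $\cD$ decomposes into finitely many open rational simplices on each of which the induced degeneration is constant.
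\end{itemize}
If these conditions hold and $\dim\cD=n-1$, then $(X,D)$ has a special test configuration whose central fiber is a toric variety.
\end{theorem}

For affine log Calabi--Yau varieties these statements can be read off from regular functions. Liu \cite{Liu26} orders the lc places by setting $v\preceq w$ if $v(g)\leq w(g)$ for all regular functions $g$. He proves that a \emph{finitely generated} lc place is special exactly when it is maximal. In part (b) below, finite generation is a conclusion.

\begin{corollary}\label{cor:affine}
Suppose $D+\Delta$ is reduced and its complement $X^\circ$ is klt.
\begin{itemize}
\item[(a)] $\cD^{KV}$ is homotopy equivalent to the set of $v\in\cD$ such that $v(g)>0$ for some nonzero $g\in\OO(X^\circ)$.
\item[(b)] Special valuations are dense among the maximal ones. If $\cD$ is a cycle, every interior point of the maximal locus is special.
\end{itemize}
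\end{corollary}

Our last theorem concerns all special valuations at once. We normalize them by $A(v)=1$ and use the topology of pointwise convergence. Let $S(v)$ be the expected vanishing order and $\delta(X,D)=\inf A/S$ the stability threshold. A space is \emph{weakly contractible} if it is nonempty and every map from a sphere to it is null-homotopic.

\begin{theorem}\label{thm:contractible}
The following spaces are weakly contractible.
\begin{itemize}
\item[(a)] For a klt Fano pair $(X,D)$ and $\delta(X,D)<c\leq1$, the space of special valuations with $A(v)<cS(v)$.
\item[(b)] For a klt singularity $o\in(X,D)$ and $V>\widehat{\vol}(o,X,D)$, the space of Koll\'ar valuations with $\widehat{\vol}(v)<V$.
\item[(c)] For a klt Fano fibration germ $(X,D)\to Z\ni o$ with $\dim Z>0$, the space of all special valuations centered over $o$. This includes the space of all Koll\'ar valuations of a klt singularity.
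\end{itemize}
\end{theorem}

\begin{remark}
The nonemptiness of the spaces in (a), for $c=1$, and in (b) goes back to Li and Xu \cite{LX14,LX20}. Theorem~\ref{thm:contractible} says that the special valuations they produce are unique up to a contractible space of choices. In particular, any two destabilizing special valuations are joined by a path of destabilizing special valuations. This is an analog of the convexity of the set of destabilizing one-parameter subgroups in geometric invariant theory \cite{Kem78}.
\end{remark}

\begin{remark}
We do not decide which boundary points of the exposed locus are special, and we do not construct a triangulation of all of $\cD^{KV}$.
\end{remark}

\subsection*{Sketch of the proof}
From one non-lc divisor, tie-breaking and the MMP produce one special divisor, as in \cite{Xu14}. We carry this out for a compact family of divisors on a single log resolution. Ties can no longer be avoided. However, after a small ample perturbation the tied divisors always span a simplex of special valuations, by the mechanism behind the special complements of \cite{LXZ22,XZ25}. These simplices fit together, and we obtain a special valuation depending continuously on the parameter. This choice is unique up to homotopy (Theorem~\ref{thm:selection}).

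It follows that the special valuations violating log canonicity of a given linear system form a weakly contractible space. The corresponding subset of $\cD$ is contractible by an MMP argument, and a covering argument gives Theorem~\ref{thm:homotopy}. For Theorems~\ref{thm:exposed} and \ref{thm:finite}, we choose the family so that the selection has degree one modulo $2$. It is then surjective, while its image lies in finitely many special simplices. For Theorem~\ref{thm:contractible}, we apply the selection theorem along geodesics between valuations, following the use of geodesics in \cite{XZ21,BLXZ23}.

\section{Preliminaries}

The ground field is $\CC$. We treat the global and local cases together.

\medskip
\noindent\textbf{Set-up.} Let $f:X\to Z$ be a projective morphism of normal varieties, with $Z$ affine, $f_*\OO_X=\OO_Z$ and $n=\dim X\geq1$. Let $o\in Z$ be a closed point with ideal $\mm_o$. Let $(X,D)$ be a klt pair with $\QQ$-coefficients such that $L=-(K_X+D)$ is ample. In the \emph{projective case} $Z$ is a point, so $\mm_o=0$. In the \emph{local case} $X=Z$.

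\subsection{Valuations and dual complexes}
We refer to \cite{JM12,BdFFU15} for the facts in this subsection. Let $\cV$ be the space of real valuations of $\CC(X)$ centered in $f^{-1}(o)$ with $A(v)=1$, with the topology of pointwise convergence. For a nonzero ideal $\fa\subseteq\OO_X$, the function $v\mapsto v(\fa)$ is continuous and bounded on $\cV$. We write $u\geq cv$ if $u(\fa)\geq c\,v(\fa)$ for all such $\fa$.

By a \emph{log resolution} $\mu:(W,F=\sum F_i)\to X$ we mean a projective one, such that $F$ contains the exceptional locus and the strict transform of $D$. We also require an effective exceptional $\QQ$-divisor $Q$ with $\mu^*L-Q$ ample. Resolutions obtained by successive blow-ups have this property. They can be chosen to resolve finitely many given ideals and divisors, meaning that the pullbacks are divisors supported on $F$.

Let $\QM(W,F)$ be the cone complex of monomial valuations. The dual complex $\cD(W,F)$ is its slice $A=1$, with vertices $e_i=\ord_{F_i}/A(F_i)$. The retraction $r$ onto $\QM(W,F)$ satisfies
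\begin{equation}\label{eq:retraction}
r(u)(F_i)=u(F_i),\qquad u\geq r(u),\qquad A(u)\geq A(r(u)),
\end{equation}
and the last inequality is strict unless $u=r(u)$. If two valuations $w,v$ lie in one cone and their weights satisfy $w_i\geq cv_i$, then $w\geq cv$.

\subsection{Log canonical centers and dlt models}

\begin{lemma}\label{lem:connected}
Let $(Y,\Theta)$ be lc, and let $\pi:Y\to Z'$ be projective with $\pi_*\OO_Y=\OO_{Z'}$ and $-(K_Y+\Theta)$ relatively ample. If two lc centers $V_1,V_2$ both meet a fiber of $\pi$, then the intersection of $V_1\cap V_2$ with this fiber is nonempty and connected.
\end{lemma}
\begin{proof}
For every union $V$ of lc centers, $R^1\pi_*\mathcal I_V=0$ by the Ambro--Fujino vanishing theorem \cite[Theorem 11.1]{Fuj11}. Hence $\OO_{Z'}\to\pi_*\OO_V$ is surjective, and the fibers of $V\to Z'$ are connected. Apply this to $V_1\cup V_2$, and then to $V_1\cap V_2$, which is a union of lc centers by \cite[Theorem 9.1]{Fuj11}.
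\end{proof}

\begin{lemma}\label{lem:dlt}
Let $\mu:W\to X$ be a log resolution. Let $B$ be a $\QQ$-divisor on $W$ with coefficients at most $1$ whose support, together with the exceptional locus, is snc. Assume $\mu_*B\geq0$ and $K_W+B\sim_\QQ0$. Then there is a birational contraction $W\dashrightarrow Y$ over $X$ such that:
\begin{itemize}
\item it contracts exactly the $\mu$-exceptional divisors not contained in $B^{=1}$;
\item it is an isomorphism at the generic point of every stratum of $B^{=1}$;
\item $(Y,B_Y)$ is $\QQ$-factorial, dlt, projective over $X$, and crepant to $(W,B)$.
\end{itemize}
In particular, $B^{=1}$ and $\lfloor B_Y\rfloor$ have the same dual complex.
\end{lemma}
\begin{proof}
Choose $N\geq0$ whose support is the union of the exceptional divisors outside $B^{=1}$, such that their coefficients in $B+N$ lie in $(0,1)$. Then $(W,B+N)$ is dlt and $K_W+B+N\sim_\QQ N$. An MMP with scaling over $X$ terminates and contracts $N$ \cite[Theorem 1.8]{Bir12}. Every contracted curve is $N$-negative, so the MMP is an isomorphism off the support of $N$. This support contains no stratum of $B^{=1}$. Finally, $K_W+B$ and $K_Y+B_Y$ are both pullbacks of $K_X+\mu_*B$.
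\end{proof}

\subsection{Special valuations}

\begin{definition}
A \emph{qdlt Fano type model} is a projective birational morphism $\nu:(Y,E)\to X$, with $E\neq0$ a reduced divisor lying over $o$, for which there is a $\QQ$-divisor $\Gamma\geq0$ such that
\[
(Y,E+\Gamma)\text{ is qdlt},\quad \lfloor E+\Gamma\rfloor=E,\quad E+\Gamma\geq\nu_*^{-1}D,
\]
and $-(K_Y+E+\Gamma)$ is ample. A valuation is \emph{special} if it lies in $\QM(Y,E)$ for such a model. We write $\cS\subseteq\cV$ for the subspace of special valuations.
\end{definition}

By Lemma~\ref{lem:connected}, $(Y,E+\Gamma)$ has a unique minimal lc center. So $\QM(Y,E)$, which is the set of its lc places, is a single simplicial cone. A \emph{special polytope} is a nonempty intersection of $\cV$ with a rational polyhedral subcone of some $\QM(Y,E)$. A face $\tau$ of $\cD(W,F)$ is a \emph{special face} if every face of $\tau$, including $\tau$, equals $\QM(Y,E)\cap\cV$ for some qdlt Fano type model.

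\begin{theorem}[{\cite[Theorem 4.2]{LXZ22}, \cite{XZ25}, \cite[Chapter 5]{Xu25}}]\label{thm:fg}
In the projective case, this definition of special valuations agrees with the one in the introduction. For a qdlt Fano type model $(Y,E)$, all valuations in the interior of $\QM(Y,E)$ induce isomorphic degenerations.
\end{theorem}

In the local case, special valuations are the Koll\'ar valuations \cite{XZ25,LX24,Che24}.

\subsection{Test functions}
Let $\cP_0$ be the set of functions $v\mapsto v(\fa)/m$, where $m>0$, the divisor $mL$ is Cartier, $\fa$ is a nonzero ideal cosupported in $f^{-1}(o)$, and $\fa\otimes\OO_X(mL)$ is globally generated. Let $\cP$ be the closure of $\cP_0$ in the supremum norm on $\cV$. In the projective case, $v\mapsto v(G)$ lies in $\cP_0$ for every effective $G\sim_\QQ L$.

The set $\cP_0$ contains $0$. Sums and products of powers of ideals show that it is closed under minima and rational convex combinations. Hence $\cP$ is convex and closed under minima. For $\varphi\in\cP$ we define the open set
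\[
U(\varphi)=\{v\in\cV:\varphi(v)>1\}.
\]
We have $U(\min\{\varphi,\psi\})=U(\varphi)\cap U(\psi)$. For a convex combination with positive coefficients $\rho_j$,
\begin{equation}\label{eq:convex}
\bigcap_jU(\varphi_j)\subseteq U\Big(\sum_j\rho_j\varphi_j\Big)\subseteq\bigcup_jU(\varphi_j).
\end{equation}

\section{A Selection Theorem for Special Valuations}

In this section we show that special valuations can be chosen continuously in families.

\medskip
\noindent\textbf{Set-up.} Let $\cW$ denote either $\cV$ or, in the projective case, the dual complex
\[
\cD=\{v\in\cV:v(\Delta)=1\}
\]
of a $\QQ$-complement $\Delta$. In the second case, all log resolutions are required to resolve $\Delta$.

Let $P$ be a compact metric space. A \emph{family} over $P$ is a continuous map $P\to\cP$, $p\mapsto\varphi_p$, such that $U(\varphi_p)\cap\cW\neq\varnothing$ for all $p$. It is \emph{finite} if it takes values in the convex hull of finitely many elements of $\cP_0$. A \emph{section} is a continuous map $g:P\to\cS\cap\cW$ with $g(p)\in U(\varphi_p)$ for all $p$. A map is \emph{polyhedral} if its image lies in a union of special faces of a single $\cD(W,F)$, all contained in $\cW$. The smallest face containing a point is the \emph{carrier} of that point.

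\begin{theorem}\label{thm:selection}
Let $\varphi$ be a family over $P$.
\begin{itemize}
\item[(a)] There is a polyhedral section $g$ such that the carrier of $g(p)$ lies in $U(\varphi_p)$ for all $p$.
\item[(b)] Any two sections are homotopic through sections.
\end{itemize}
\end{theorem}

\subsection{Neighborhoods of special valuations}

\begin{lemma}\label{lem:peak}
For every special polytope $\sigma$ there is $\psi_\sigma\in\cP_0$ such that $\psi_\sigma\leq1$ on $\cV$, with equality exactly on $\sigma$. Moreover, $(1+\eta)\psi_\sigma\in\cP_0$ for all small rational $\eta>0$.
\end{lemma}
\begin{proof}
Let $\sigma\subseteq\QM(Y,E)$, with $\nu$ and $\Gamma$ as in the definition. Let $\xi$ be the generic point of the minimal lc center. The polytope $\sigma$ is cut out by finitely many inequalities $v(M_j)\geq v(N_j)$, where $M_j\neq N_j$ are effective divisors supported on $E$ and Cartier at $\xi$.

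Choose sections $s_j,t_j$ of a sufficiently ample line bundle whose divisors agree with $M_j,N_j$ near $\xi$. Choose an effective Cartier divisor $R$ with $\xi\notin R$ and $R\geq\sum_j(\dv(t_j)-N_j)$. For small rational $\epsilon>0$, put
\[
\Theta=E+\Gamma+\epsilon R+\epsilon\sum_j\big(\dv(s_j+t_j)-\dv(t_j)\big).
\]
Then $\Theta\geq\nu_*^{-1}D$, because $D$ has coefficients less than $1$, and $-(K_Y+\Theta)$ is ample. At $\xi$, the sections $s_j$ and $t_j$ are distinct monomials up to units. So for $v\in\QM(Y,E)$,
\[
A_{Y,\Theta}(v)=\epsilon\sum_j\max\{0,v(N_j)-v(M_j)\}.
\]
Fix a log resolution of all these divisors. For small $\epsilon$, its components with positive log discrepancy for $E+\Gamma$ also have positive log discrepancy for $\Theta$. Hence $(Y,\Theta)$ is lc, and its lc places form exactly the cone over $\sigma$.

Choose a small rational $a>0$ and a general effective $H\sim_\QQ-(K_Y+\Theta)-a\nu^*L$ with small coefficients. Write $\nu_*(\Theta+H)=D+G$. Then
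\[
0\leq G\sim_\QQ(1-a)L,\qquad K_Y+\Theta+H=\nu^*(K_X+D+G).
\]
Thus $v(G)\leq1$ on $\cV$, with equality exactly on $\sigma$. Take $m$ sufficiently divisible, and then $N$ with $Nv(\mm_o)\geq m$ on $\sigma$. Put
\[
\fa=\OO_X(-mG)+\mm_o^N\OO_X,\qquad \psi_\sigma(v)=v(\fa)/m.
\]
The sheaf $\fa\otimes\OO_X(m(1-a)L)$ is globally generated, so $\psi_\sigma/(1-a)\in\cP_0$. All the assertions follow.
\end{proof}

\begin{lemma}\label{lem:basis}
Let $v\in\cS$, let $N$ be a neighborhood of $v$ in $\cV$, and let $\epsilon>0$. There is $\varphi\in\cP_0$ with $v\in U(\varphi)\subseteq N$ such that $u\geq(1-\epsilon)v$ for all $u\in U(\varphi)$.
\end{lemma}
\begin{proof}
We may assume $N=\{u:|u(g_j)-v(g_j)|<\epsilon\text{ for all }j\}$ for finitely many rational functions $g_j$. Choose a special polytope $\sigma\ni v$ so small that $\sigma\subseteq N$ and $w\geq(1-\epsilon/2)v$ for all $w\in\sigma$. Let $(W,F)$ resolve the divisors $\dv(g_j)$ and the ideal defining $\psi_\sigma$. As $\eta\to0$, the compact sets
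\[
K_\eta=\{w\in\QM(W,F):A(w)\leq1,\ (1+\eta)\psi_\sigma(w)\geq1\}
\]
decrease to $\sigma$. So for small $\eta$, every $w\in K_\eta$ satisfies $|w(g_j)-v(g_j)|<\epsilon$. Comparing weights with nearby points of $\sigma$, we also get $w\geq(1-\epsilon)v$.

Take $\varphi=(1+\eta)\psi_\sigma$. If $u\in U(\varphi)$, then \eqref{eq:retraction} gives $r(u)\in K_\eta$, $u(g_j)=r(u)(g_j)$ and $u\geq r(u)$.
\end{proof}

\subsection{Existence of sections}

\begin{lemma}\label{lem:face}
Let $\mu:(W,F)\to X$ be a log resolution. Let $B=\sum b_iF_i$ be an $\RR$-divisor with $b_i\leq1$, such that $\mu_*B\geq D$ and $-(K_W+B)$ is ample. Suppose $E=B^{=1}$ is nonzero and lies over $o$. Then every nonempty set of components of $E$ is the vertex set of exactly one face of $\cD(W,F)$, and this face is special.
\end{lemma}
\begin{proof}
Ampleness is an open condition. So we may assume $B$ is rational, and we may replace $E$ by any nonzero subdivisor after lowering coefficients slightly. It therefore suffices to find a dlt Fano type model $(Y,E_Y)$ with $\QM(Y,E_Y)=\QM(W,E)$.

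Let $H\sim_\QQ-(K_W+B)$ be general with small coefficients, and apply Lemma~\ref{lem:dlt} to $B+H$. We obtain a dlt pair $(Y,B_Y+H_Y)$ with $K_Y+B_Y+H_Y\sim_\QQ0$ and with cone of lc places $\QM(W,E)$.

Let $C$ be an ample divisor on $Y$, with strict transform $C_W$. For small rational $a>0$, the divisor $H-aC_W$ is ample. Let $R\sim_\QQ H-aC_W$ be general and effective. Its pushforward $R_Y$ contains no lc center, since $W\dashrightarrow Y$ is an isomorphism at their generic points. For small rational $\epsilon>0$, set
\[
\Theta=B_Y+(1-\epsilon)H_Y+\epsilon R_Y.
\]
Then $(Y,\Theta)$ is dlt, $\lfloor\Theta\rfloor=E_Y$, and $\Theta$ is at least the strict transform of $D$. The divisor $-(K_Y+\Theta)\sim_\QQ\epsilon aC$ is ample.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $\varphi$ be a finite family, and let $(W,F)$ be any log resolution of the finitely many ideals defining it. There is a continuous map $g:P\to\cD(W,F)$ such that the carrier of $g(p)$ is a special face contained in $U(\varphi_p)\cap\cW$.
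\end{proposition}
\begin{proof}
\textit{Step 1.} We reduce to the case $\cW=\cV$.

Suppose $\cW=\cD$, and let $\theta(v)=v(\Delta)\leq1$. Replace $\varphi_p$ by $(1-s)\theta+s\varphi_p$ with $s>0$ small. This does not enlarge $U(\varphi_p)$ and does not change its intersection with $\cD$. After the replacement, every vertex $e_i\in U(\varphi_p)$ has $\theta(e_i)=1$. So every face contained in $U(\varphi_p)$ lies in $\cD$.

\medskip
\textit{Step 2.} We attach a special face to each $p$.

The function $\varphi_p$ is linear on each cone of $\QM(W,F)$. By \eqref{eq:retraction}, its maximum on $\cV$ is attained at a vertex. By compactness, these maxima are at least some constant $M_0>1$. Write $a_i=A(F_i)$ and $Q=\sum q_iF_i$. Fix $\epsilon>0$ such that $\epsilon<1-1/M_0$ and $(1-\epsilon q_i/a_i)M_0>1$ for all $i$. Put
\[
x_i(p)=\frac{\varphi_p(e_i)}{1-\epsilon q_i/a_i},\qquad M(p)=\max_ix_i(p),\qquad I(p)=\{i:x_i(p)=M(p)\}.
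\]
Then $M(p)\geq M_0$. Let $c=1/M(p)$, and define $B=\sum b_iF_i$ by
\[
b_i=1-a_i+ca_i\varphi_p(e_i)+\epsilon q_i=1-(a_i-\epsilon q_i)(1-cx_i(p)).
\]
We have $\mu_*B\geq D$. We also have $b_i\leq1$, with equality exactly for $i\in I(p)$. For these $i$, the divisor $F_i$ lies over $o$ because $\varphi_p(e_i)>0$. Finally,
\[
-(K_W+B)=c\Big(\mu^*L-\sum_ia_i\varphi_p(e_i)F_i\Big)+(1-c-\epsilon)\mu^*L+\epsilon(\mu^*L-Q).
\]
The first term is nef by the definition of $\cP_0$, the second is nef, and the third is ample. By Lemma~\ref{lem:face}, each nonempty subset of $I(p)$ spans a unique face, which is special. As $p$ varies, these faces form a simplicial subcomplex of $\cD(W,F)$.

\medskip
\textit{Step 3.} We construct $g$.

For $\rho>0$, let $I_\rho(p)=\{i:x_i(p)>M(p)-\rho\}$. If $\rho$ is small, then $\varphi_p(e_i)>1$ for all $p$ and all $i\in I_\rho(p)$, by the choice of $\epsilon$.

For small $\rho$, each $I_\rho(p)$ is also contained in $I(p')$ for some $p'$. Otherwise there would be $\rho_k\to0$ and $p_k\to p'$ such that $I_{\rho_k}(p_k)$ is a fixed set not contained in $I(p')$. This contradicts the continuity of the $x_i$. Now set
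\[
g(p)=\frac{\sum_iy_i(p)e_i}{\sum_iy_i(p)},\qquad y_i(p)=\max\{0,x_i(p)-M(p)+\rho\}.
\]
This is a continuous map to the subcomplex of Step 2. The carrier of $g(p)$ is spanned by $I_\rho(p)$, so it lies in $U(\varphi_p)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:selection}}
\begin{proof}
\textit{Step 1.} We approximate $\varphi$ by a finite family and prove (a).

Let $\kappa>0$. A partition of unity gives a continuous map $\varphi''$, with values in the convex hull of finitely many elements of $\cP_0$, such that $|\varphi''_p-\varphi_p|<\kappa$. Then $\varphi'=\varphi''/(1+\kappa)$ satisfies
\[
\{\varphi_p>1+2\kappa\}\subseteq U(\varphi'_p)\subseteq U(\varphi_p).
\]
By compactness of $P$, for small $\kappa$ this is a finite family, and finitely many given sections of $\varphi$ are sections of $\varphi'$. Proposition~\ref{prop:finite} now gives (a).

\medskip
\textit{Step 2.} We prove (b) for two polyhedral sections $g_0,g_1$.

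By Step 1 we may assume $\varphi$ is finite. Let $K_i\subseteq\cW$ be a complex of special faces containing $g_i(P)$. After repeated barycentric subdivision, the smallest simplex $\sigma_i(p)$ of $K_i$ containing $g_i(p)$ lies in $U(\varphi_p)$ for every $p$. All simplices of $K_i$ are special polytopes.

Let $(\beta_\sigma)_{\sigma\in K_i}$ be the barycentric coordinates of one further barycentric subdivision, and put
\[
\chi^i_p=\sum_{\sigma\in K_i}\beta_\sigma(g_i(p))\,\psi_\sigma.
\]
The simplices with nonzero coefficient form a chain of faces of $\sigma_i(p)$. Thus $\chi^i_p\leq1$, with equality on the smallest simplex of the chain. For $|t|<1$ define
\[
\Phi_{p,t}=(1-|t|)\varphi_p+|t|\chi^i_p,
\]
where $i=0$ for $t\leq0$ and $i=1$ for $t\geq0$. The set $U(\Phi_{p,t})$ lies in $U(\varphi_p)$. It contains that smallest simplex, so it meets $\cW$.

Choose $(W,F)$ resolving the ideals that define $\varphi$ and all the $\psi_\sigma$. There is $\kappa>0$ such that each $\psi_\sigma(e)$, for $e$ a vertex of $\cD(W,F)$, is either $1$ or at most $1-\kappa$. Choose $s\in(0,1)$ with
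\[
(1-s)(1-\kappa)+s\sup_{p,v}\varphi_p(v)\leq1.
\]
Proposition~\ref{prop:finite} gives a section $g$ of $\Phi$ over $P\times[-1+s,1-s]$ with values in $\cD(W,F)$. It is a homotopy through sections of $\varphi$ between its two ends $g'_0,g'_1$.

Let $e$ be a vertex of the carrier of $g_i'(p)$. Then $\chi_p^i(e)>1-\kappa$, so $\psi_\sigma(e)=1$ for some face $\sigma$ of $\sigma_i(p)$. Hence $e\in\sigma_i(p)$. Since $\psi_{\sigma_i(p)}$ is linear on the carrier, we get $g_i'(p)\in\sigma_i(p)$. The straight-line homotopy in $K_i$ then joins $g_i'$ to $g_i$ through sections.

\medskip
\textit{Step 3.} We show that every section $h$ is homotopic through sections to a polyhedral one.

For each $j\geq1$, Lemma~\ref{lem:basis} provides finitely many points $p_{j\alpha}\in P$, functions $\psi_{j\alpha}\in\cP_0$, and a partition of unity $(\rho_{j\alpha})_\alpha$ such that:
\begin{itemize}
\item $u\geq(1-1/j)h(p_{j\alpha})$ for all $u\in U(\psi_{j\alpha})$;
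\item if $\rho_{j\alpha}(p)>0$, then $h(p)\in U(\psi_{j\alpha})$ and $\operatorname{dist}(p,p_{j\alpha})<1/j$.
\end{itemize}
Put $\varphi^j_p=\min\{\varphi_p,\sum_\alpha\rho_{j\alpha}(p)\psi_{j\alpha}\}$. Then $h(p)\in U(\varphi_p^j)$. So linear interpolation from $\varphi^j$ to $\varphi^{j+1}$ is a family over $P\times[0,1]$, and it has a polyhedral section by (a).

The adjacent ends of consecutive such sections can be joined using Step 2. Concatenating, we get a continuous map $H:P\times[1,\infty)\to\cS\cap\cW$ such that $H(\cdot,1)$ is polyhedral and
\[
H(p,t)\in U(\varphi^j_p)\cup U(\varphi^{j+1}_p)\subseteq U(\varphi_p)\qquad\text{for }t\in[j,j+1].
\]
By \eqref{eq:convex}, for such $t$ we have $H(p,t)\geq(1-1/j)h(p')$ for some $p'$ within distance $1/j$ of $p$.

Set $H(p,\infty)=h(p)$. Suppose $\psi\in\cP_0$ and $h(p_0)\in U(\psi)$. The last inequality and the continuity of $\psi\circ h$ show that $H(p,t)\in U(\psi)$ for $(p,t)$ near $(p_0,\infty)$. These sets $U(\psi)$ form a neighborhood basis of $h(p_0)$ by Lemma~\ref{lem:basis}. So $H$ is continuous on $P\times[1,\infty]$. Together with Step 2, this proves (b).
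\end{proof}

\begin{corollary}\label{cor:selection}
\leavevmode
\begin{itemize}
\item[(a)] If $\varphi\in\cP$ and $U(\varphi)\cap\cW\neq\varnothing$, then $U(\varphi)\cap\cW\cap\cS$ is weakly contractible.
\item[(b)] Every continuous map $h:P\to\cS\cap\cW$ is homotopic in $\cS\cap\cW$ to a polyhedral map.
\end{itemize}
\end{corollary}
\begin{proof}
For (a), apply Theorem~\ref{thm:selection} to constant families. For (b), Lemma~\ref{lem:basis}, a partition of unity and \eqref{eq:convex} give a family of which $h$ is a section.
\end{proof}

\section{Special Valuations in the Dual Complex}

Throughout this section we are in the projective case, and $\cW=\cD$. Thus $\cS\cap\cW=\cD^{KV}$.

\subsection{Contractible subsets of the dual complex}
The next proposition is a variant of the contractibility results for dual complexes of log Fano pairs in \cite{dFKX17,Nak21}. The proof follows the method of \cite{dFKX17,KX16}.

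\begin{proposition}\label{prop:contractible}
For $\varphi\in\cP_0$, the set $U(\varphi)\cap\cD$ is empty or contractible.
\end{proposition}
\begin{proof}
Assume the set is nonempty, and let $(W,F)$ resolve the ideal defining $\varphi$. Then $\cD$ is a subcomplex of $\cD(W,F)$, and $\varphi$ is linear on its cells. So $U(\varphi)\cap\cD$ deformation retracts onto the subcomplex $K$ of cells whose vertices all satisfy $\varphi>1$. After multiplying $\varphi$ by a rational number slightly less than $1$, which does not change $K$, we may assume that $\varphi\neq1$ at every vertex.

Write $\varphi(v)=v(\fa)/m$, and let $mG$ be the divisor of a general section of $\fa\otimes\OO_X(mL)$. Apply Lemma~\ref{lem:dlt} to the crepant pullback of $(X,D+\Delta)$. We obtain $\nu:(Y,B_Y)\to X$, all of whose exceptional divisors lie in $E=\lfloor B_Y\rfloor$. Write $E=E^++E^-$ according to the sign of $\varphi-1$. Then $K$ is the dual complex of $E^+$, and
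\[
0\sim_\QQ\nu^*(G-\Delta)=N^+-N^-+G'-\Delta'.
\]
Here $N^\pm$ is effective with support $E^\pm$, and $G',\Delta'$ are the parts of the strict transforms of $G,\Delta$ outside $E$. The divisor $G'$ contains no lc center, because this is true on $W$. So for small rational $\epsilon>0$, the divisor
\[
\Theta=B_Y+\epsilon(G'-\Delta'-N^-)
\]
is a dlt boundary with $\lfloor\Theta\rfloor=E^+$ and $K_Y+\Theta\sim_\QQ-\epsilon N^+$.

Run a $(K_Y+\Theta)$-MMP ending with a Mori fiber space $\pi:Y'\to Z'$ \cite{BCHM10}. Each extremal ray is positive on the transform of $N^+$, and hence on some component of the reduced boundary. By \cite[Theorem 19]{dFKX17}, a flip or divisorial contraction of such a ray induces a collapse of the dual complex. So $K$ is homotopy equivalent to the dual complex of $\lfloor\Theta_{Y'}\rfloor$.

Some component $E_0$ of $\lfloor\Theta_{Y'}\rfloor$ is positive on the ray of $\pi$, and so it dominates $Z'$. Let $V$ be a stratum not contained in $E_0$. By Lemma~\ref{lem:connected}, the map $V\cap E_0\to\pi(V)$ is surjective with connected fibers. Hence $V\cap E_0$ is nonempty and connected. As the pair is dlt, it is a single stratum. Therefore the dual complex is a cone with apex $E_0$.
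\end{proof}

\subsection{Proof of Theorem~\ref{thm:homotopy}}
\begin{proof}
The sets $U(\varphi)\cap\cD$, for $\varphi\in\cP_0$, form an open cover of $\cD^+$ that is closed under finite intersections. Lemma~\ref{lem:basis} gives $\cD^{KV}\subseteq\cD^+$. By Corollary~\ref{cor:selection}(a) and Proposition~\ref{prop:contractible}, each inclusion
\[
U(\varphi)\cap\cD^{KV}\hookrightarrow U(\varphi)\cap\cD
\]
is a weak homotopy equivalence. A map that is a weak equivalence over every member of such a cover is a weak equivalence \cite[Theorem 6]{McC66}.

The space $\cD^{KV}$ is finite-dimensional, separable and metrizable. By Lemma~\ref{lem:basis} and Corollary~\ref{cor:selection}(a), it has a basis of weakly contractible open sets. So it is locally $k$-connected for all $k$, and hence an absolute neighborhood retract \cite[Chapter V, Theorem 7.1]{Hu65}. Both $\cD^{KV}$ and $\cD^+$ therefore have the homotopy type of CW complexes \cite{Mil59}. By Whitehead's theorem, the inclusion is a homotopy equivalence.

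A nonzero class in $H_k(\cD^{KV};\ZZ/2)$ is pushed forward from a finite complex. By Corollary~\ref{cor:selection}(b), it comes from a complex of special faces. So there is a special face of dimension $k$. An interior point of rational rank $k+1$ gives a degeneration with a faithful action of $\mathbb G_m^{k+1}$, through the grading by its value group. By Theorem~\ref{thm:fg}, the rational interior points give the same degeneration.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:exposed} and \ref{thm:finite}}

\begin{remark}\label{rem:cycle}
Being a cycle is invariant under subdivision. Suppose $K_X+D+\Delta\sim0$ and $\dim\cD=n-1$. On a dlt modification all minimal strata have the same dimension \cite[Theorem 4.40]{Kol13}, so they are points. By adjunction, each one-dimensional stratum is a $\PP^1$ with an integral different of degree $2$. It therefore contains exactly two point strata, and $\cD$ is a cycle.
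\end{remark}

\begin{lemma}\label{lem:exposed}
A point $v\in\cD$ is exposed if and only if the sets $U(\varphi)\cap\cD$ containing $v$, with $\varphi\in\cP_0$, form a neighborhood basis of $v$ in $\cD$.
\end{lemma}
\begin{proof}
Let $v$ be exposed and $N$ an open neighborhood of $v$. For $w\in\cD\setminus N$, take the divisor $G$ in the definition and multiply it by a rational number slightly less than $1$. This gives $\varphi_w\in\cP_0$ with $\varphi_w(v)>1>\varphi_w(w)$. Finitely many of the sets $\{\varphi_w<1\}$ cover the compact set $\cD\setminus N$. The minimum $\varphi$ of these functions satisfies $v\in U(\varphi)\cap\cD\subseteq N$. If $N=\cD$, we simply use $v\in\cD^+$.

Conversely, suppose $\varphi(v)>1\geq\varphi(w)$. A general divisor $G\sim_\QQ L$ from the linear system defining $\varphi$ has $v(G)\geq\varphi(v)$ and $w(G)=\varphi(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exposed}]
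Part (a) follows from Lemmas~\ref{lem:basis} and \ref{lem:exposed} and Corollary~\ref{cor:selection}(a).

For (b), we first show that every compact set $C\subseteq O$ is covered by finitely many special faces contained in $O$. Fix a metric on $\cD$, and let $d=\dim\cD$. Take a small $\eta>0$ and a fine triangulation of $\cD$. Let $P$ be the union of the closed $d$-simplices meeting the $3\eta$-neighborhood of $C$; we may assume $P\subseteq O$. Let $z$ be the sum of these simplices, as a chain modulo $2$. Since $\cD$ is a cycle, $\partial z$ is supported outside the $3\eta$-neighborhood of $C$.

As $\cD$ is a compact polyhedron, there is $\epsilon>0$ such that any two $\epsilon$-close maps to $\cD$ are joined by a homotopy with tracks of diameter less than $\eta$. By Lemma~\ref{lem:exposed}, $P$ is covered by finitely many sets $U(\varphi_\alpha)\cap\cD\subseteq O$ of diameter less than $\epsilon$. Take a subordinate partition of unity, and put $\varphi_p=\sum\rho_\alpha(p)\varphi_\alpha$. By \eqref{eq:convex}, the set $U(\varphi_p)\cap\cD$ contains $p$ and lies in $O$, within distance $\epsilon$ of $p$.

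Let $g:P\to\cD$ be the section given by Theorem~\ref{thm:selection}(a). It is $\epsilon$-close to the inclusion. Let $x$ be an interior point of a $d$-simplex, within distance $\eta$ of $C$. The homotopy from the inclusion to $g$ keeps $\partial z$ away from $x$. Therefore
\[
[g_*z]=[z]\neq0\quad\text{in }H_d(\cD,\cD\setminus\{x\};\ZZ/2),
\]
and so $x\in g(P)$. Such points are dense near $C$, and $g(P)$ is closed. Hence $C\subseteq g(P)$. The carriers of the points of $g(P)$ are the required faces.

Now write $O=\bigcup C_j$, with compact sets $C_j$ contained in open sets $O_j\subseteq O$ that form a locally finite family in $O$. Apply the above to each pair $C_j\subseteq O_j$, and take all the resulting simplices together with their faces. The degeneration is constant on their relative interiors by Theorem~\ref{thm:fg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Clearly (c) implies (b), and (b) implies (a) by Theorem~\ref{thm:homotopy}. Assume (a). Then $\cD^{KV}\hookrightarrow\cD$ has a homotopy inverse $g$, which we may take to be polyhedral by Corollary~\ref{cor:selection}(b). As a self-map of $\cD$, it fixes the fundamental class modulo $2$. This class is nonzero in $H_d(\cD,\cD\setminus\{x\};\ZZ/2)$ for a dense set of points $x$, so $g$ is surjective.

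Hence $\cD$ is a union of special faces of one log resolution, and (c) follows from Theorem~\ref{thm:fg}. If $d=n-1$, then Theorem~\ref{thm:homotopy} gives a special degeneration with a faithful action of $\mathbb G_m^n$. It is normal of dimension $n$, hence toric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:affine}]
The divisors $\Delta$ and $D+\Delta$ have the same support. So $X^\circ$ is affine, and the effective divisors $G\sim_\QQ L$ have the form $\Delta+\frac1m\dv(g)$ with $0\neq g\in\OO(X^\circ)$. Every such $g$ occurs for large $m$. For $v\in\cD$ we have $v(G)-A(v)=v(g)/m$. Thus (a) is Theorem~\ref{thm:homotopy}.

For (b), it suffices by Theorem~\ref{thm:exposed} to show that exposed and maximal points coincide. A nontrivial lc place has no center on $X^\circ$, so it is negative on some regular function.

Suppose $v$ is exposed and $v\preceq w$. Then $w$ is positive wherever $v$ is, so $w=cv$ for some $c>0$. Since $v$ takes both signs, $c=1$.

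Suppose $v$ is maximal. Then $v$ is not dominated by the trivial valuation, so $v\in\cD^+$. If $v$ is not exposed, there is $w\in\cD\setminus\{v\}$ such that the semigroup $\{(v(g),w(g))\}\subseteq\RR^2$ misses the quadrant $\{x>0,\ y<0\}$. So does its closed convex cone. By separation, $a\,v(g)\leq b\,w(g)$ for all $g$, where $a,b\geq0$ are not both zero. Here $b\neq0$ since $v$ takes a positive value, and $a\neq0$ since $w$ takes a negative value. Then $v\preceq(b/a)w$, which contradicts maximality.
\end{proof}

\section{Destabilizing Valuations and Normalized Volumes}

In this section $\cW=\cV$, and we prove Theorem~\ref{thm:contractible}.

\subsection{Two consequences of the selection theorem}

\begin{lemma}\label{lem:minimax}
Let $\Pi$ be a nonempty compact convex polytope and $x\mapsto\varphi_x$ an affine map $\Pi\to\cP$. If every $U(\varphi_x)$ is nonempty, then $\bigcap_xU(\varphi_x)\neq\varnothing$.
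\end{lemma}
\begin{proof}
Let $g$ be a section. The function $(x,y)\mapsto\varphi_y(g(x))$ is continuous, and it is affine in $y$. Apply Kakutani's fixed point theorem to the correspondence sending $x$ to the set of minimizers $y$. We obtain $x$ with $\varphi_y(g(x))\geq\varphi_x(g(x))>1$ for all $y$.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $O\subseteq\cV$, let $h:P\to\cS$ be continuous, and let $w\in\cS$. Suppose that for each $q\in P\times[0,1]$ we are given $\varphi_q\in\cP$ and $u_q\in\cV$, with no continuity assumption, such that:
\begin{itemize}
\item[(i)] $U(\varphi_q)\subseteq O$;
\item[(ii)] $\varphi_q(u_{q'})>1$ for all $q'$ in some neighborhood of $q$;
\item[(iii)] $u_{(p,0)}=h(p)$ and $u_{(p,1)}=w$.
\end{itemize}
Then $h$ is null-homotopic in $O\cap\cS$.
\end{lemma}
\begin{proof}
Take a partition of unity $(\rho_\alpha)$ subordinate to finitely many of the neighborhoods in (ii), centered at points $q_\alpha$. Put $\Phi_q=\sum\rho_\alpha(q)\varphi_{q_\alpha}$. By \eqref{eq:convex}, $u_q\in U(\Phi_q)\subseteq O$. The family $\Phi$ has a section by Theorem~\ref{thm:selection}(a). By part (b) of that theorem, its two ends are homotopic in $O\cap\cS$ to $h$ and to the constant map $w$.
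\end{proof}

Given $h$, $w$ and $q=(p,t)$, we use the function
\[
\ell_q=(1-t)h(p)+tw
\]
on regular functions, sections and effective $\RR$-Cartier divisors. It is usually not a valuation. By Lemma~\ref{lem:basis}, for every $\gamma>1$ and every $q$,
\begin{equation}\label{eq:near}
\ell_{q'}\geq\gamma^{-1}\ell_q\quad\text{for all $q'$ near $q$.}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:contractible}}

\begin{proof}[Proof of part (a)]
\textit{Step 1.} We pass to a fixed degree $m$.

For $m$ sufficiently divisible, let $R_m=H^0(X,mL)$ and $N=\dim R_m$. Recall that $S_m(v)$ is the maximum of $\frac1{mN}\sum v(s_i)$ over all bases $(s_i)$ of $R_m$. It is attained by every basis compatible with the filtration of $v$. By \cite{BJ20}, $S_m\to S$ pointwise on $\cV$. By \cite[Corollary 3.6]{BJ20}, for each $\epsilon>0$ we have $S_m\leq(1+\epsilon)S$ on all of $\cV$ once $m$ is large.

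Let $O=\{v\in\cV:cS(v)>1\}$, which is nonempty. For rational $0<b<c$ and large $m$, every basis of $R_m$ defines
\begin{equation}\label{eq:basis}
\varphi(u)=\frac b{mN}\sum_iu(s_i),\qquad\text{with }\varphi\in\cP_0\text{ and }U(\varphi)\subseteq O.
\end{equation}
Here we used $b\leq1$. Each point of $O$ lies in one of these sets. So there is $w\in O\cap\cS$ by Corollary~\ref{cor:selection}(a).

Let $P$ be a sphere and $h:P\to O\cap\cS$ a continuous map. The inequality $u\geq(1-\epsilon)v$ implies $S_m(u)\geq(1-\epsilon)S_m(v)$ for all $m$. So Lemma~\ref{lem:basis} and compactness give $\gamma>1$ such that $cS_m\geq\gamma^3$ on $h(P)\cup\{w\}$ for all large $m$. Fix a rational $b\in[c/\gamma,c)$, and then a large $m$. We have \eqref{eq:basis}, and
\[
bS_m\geq\gamma^2\quad\text{on }h(P)\cup\{w\}.
\]

\medskip
\textit{Step 2.} We construct $\varphi_q$ and $u_q$.

Let $\mathcal G$ be the set of convex combinations of divisors $\frac bm\dv(s)$ with $0\neq s\in R_m$. For $q=(p,t)$, choose a basis $s_1,\dots,s_N$ compatible with both $h(p)$ and $w$. Such a basis exists for any two filtrations of a finite-dimensional vector space. Put
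\[
G_q=\frac b{mN}\sum_i\dv(s_i),\qquad \varphi_q(u)=u(G_q).
\]
Then $\ell_q(G_q)\geq\gamma^2$. We claim that there is $u_q\in\cV$ such that
\begin{equation}\label{eq:uq}
G\in\mathcal G\text{ and }\ell_q(G)\geq\gamma\quad\Longrightarrow\quad u_q(G)>1.
\end{equation}

For $t=0$ take $u_q=h(p)$, and for $t=1$ take $u_q=w$. Otherwise, let $\Pi$ be the polytope of convex weights $x$ for which $G_x=\frac bm\sum x_i\dv(s_i)$ satisfies $\ell_q(G_x)\geq\gamma$. For each $x\in\Pi$, one of $h(p)$ and $w$ has value greater than $1$ on $G_x$. Lemma~\ref{lem:minimax} gives $u_q$ with $u_q(G_x)>1$ for all $x\in\Pi$.

Now let $0\neq s\in R_m$. Some $s_i$ occurring in its expansion has $u_q(s_i)\leq u_q(s)$. By compatibility, it also has $\ell_q(s_i)\geq\ell_q(s)$. Replacing each section appearing in $G$ by such an $s_i$ proves \eqref{eq:uq}.

\medskip
\textit{Step 3.} We apply Lemma~\ref{lem:contract}. Condition (i) is \eqref{eq:basis}, and (iii) holds by construction. For $q'$ near $q$, \eqref{eq:near} gives $\ell_{q'}(G_q)\geq\gamma$. Then \eqref{eq:uq} gives (ii). So $h$ is null-homotopic in $O\cap\cS$.
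\end{proof}

\begin{proof}[Proof of part (b)]
On $\cV$ the normalized volume equals $\vol$. Let $O=\{v\in\cV:\vol(v)<V\}$. In the local case, $u\mapsto\lambda u(\fa)$ lies in $\cP$ for every $\mm_o$-primary ideal $\fa$ and every $\lambda>0$. Comparing the powers of $\fa$ with the valuation ideals of $u$ gives
\begin{equation}\label{eq:vol}
\vol(u)\leq e(\fa)/u(\fa)^n,
\end{equation}
where $e$ is the Hilbert--Samuel multiplicity. For a graded sequence $\fa_\bullet$ of $\mm_o$-primary ideals, $e(\fa_m)/m^n$ converges to the multiplicity $e(\fa_\bullet)$ defined by colengths \cite{Cut14}. Applied to the valuation ideals of a point of $O$, these two facts give a nonempty set $U(\varphi)\subseteq O$. So there is $w\in O\cap\cS$.

Let $P$ be a sphere and $h:P\to O\cap\cS$ a continuous map. By Lemma~\ref{lem:basis}, $\vol$ is upper semicontinuous on $\cS$. So there is $\gamma>1$ with $\gamma^{2n}\vol<V$ on $h(P)\cup\{w\}$.

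For $q=(p,t)$, let $\fa_\lambda(q)$ be the ideal generated by the functions $g$ with $\ell_q(g)\geq\lambda$. These filtrations form the geodesic from $h(p)$ to $w$. We use two known inequalities:
\[
\operatorname{lct}(\fa_\bullet(q))\leq(1-t)A(h(p))+tA(w)=1
\]
by the summation inequality \cite[Theorem 3.11]{XZ21}, and
\[
e(\fa_\bullet(q))\leq\max\{\vol(h(p)),\vol(w)\}
\]
by convexity of multiplicities along geodesics \cite[Theorem 1.1]{BLQ24}.

Since $\operatorname{lct}(\fa_\bullet)=\inf_uA(u)/u(\fa_\bullet)$, the first inequality gives $u_q\in\cV$ with $u_q(\fa_\lambda(q))>\lambda/\gamma$ for all $\lambda>0$. For $t=0$ and $t=1$ we take $h(p)$ and $w$. The second inequality gives $m=m(q)$ with $\gamma^{2n}e(\fa_m(q))<Vm^n$. Put
\[
\varphi_q(u)=\gamma^2u(\fa_m(q))/m.
\]
Then $U(\varphi_q)\subseteq O$ by \eqref{eq:vol}. For $q'$ near $q$, \eqref{eq:near} gives $\fa_m(q)\subseteq\fa_{m/\gamma}(q')$, and so $\varphi_q(u_{q'})>1$. Lemma~\ref{lem:contract} applies.
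\end{proof}

\begin{proof}[Proof of part (c)]
Since $\dim Z>0$, the function $\varphi_N(v)=Nv(\mm_o\OO_X)$ lies in $\cP_0$ for every positive integer $N$. The open sets $U(\varphi_N)$ increase to $\cV$. By Corollary~\ref{cor:selection}(a), $\cS$ is an increasing union of weakly contractible open subsets. Hence it is weakly contractible.
\end{proof}

\section{Examples}

The set $\cD^+$ can often be computed without constructing any degeneration.

\begin{example}
Let $X$ be a smooth del Pezzo surface of degree $d$, and let $\Delta$ be an irreducible nodal anticanonical curve. The circle $\cD$ consists of $\ord_\Delta$, where $A=T$, and the valuations $v_t$ with weights $(1,t)$ at the node.

For rational $t$, the strict transform of $\Delta$ on the weighted blow-up has self-intersection $d-(1+t)^2/t$. If this is not positive, the strict transform is not big, and $T(v_t)=1+t=A(v_t)$. On the other hand, a dimension count gives $T(v_t)\geq\sqrt{dt}$ for all $t$. Since $\cD^+$ is open, we get
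\[
\cD^+=\{v_t:(1+t)^2<dt\}.
\]
So $\cD^{KV}$ is empty for $d\leq4$ and contractible for $d\geq5$. Peng \cite{Pen25} proves the sharper statement $\cD^{KV}=\cD^+$ in this case.
\end{example}

\begin{example}
Let $X=\PP^n$, and let $\Delta=\Delta_1+\dots+\Delta_k$ be an snc divisor whose components have degrees $d_i$, with $\sum d_i=n+1$ and $2\leq k\leq n$. A valuation $v\in\cD$ with weights $w_i$ satisfies
\[
A(v)=\sum_iw_i\leq(n+1)\max_i\frac{w_i}{d_i}\leq T(v).
\]
The first inequality is strict unless $(w_i)$ is proportional to $(d_i)$. Let $v_0$ be a valuation with weights $(d_i)$.
\begin{itemize}
\item[(a)] Suppose $k<n$. Then $\cD$ is a simplex, and $C=\bigcap\Delta_i$ is connected of positive dimension. The part of weight $j$ of $\gr_{v_0}\OO(m)$ is a sum of copies of $\OO_C(m-j)$, which has no sections for $j>m$. Hence $T(v_0)=A(v_0)$, and $\cD^+$ is the simplex with one interior point removed. So $\cD^{KV}$ has the homotopy type of $S^{k-2}$.
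\item[(b)] Suppose $k=n$. Then $\Delta$ consists of $n-1$ hyperplanes and a quadric, and $\cD$ is a sphere of dimension $n-1$. There are two choices of $v_0$, each centered at a point. The tangent hyperplane to the quadric at that point has $v_0$-value at least $2$, so $T(v_0)>A(v_0)$. By Theorem~\ref{thm:finite}, every lc place is special and only finitely many degenerations occur. Those induced by the open chambers of dimension $n-1$ are toric.
\end{itemize}
\end{example}

\end{document}
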